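\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diam}{diam}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}

\title{When topological full groups are Kazhdan}
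\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a necessary and sufficient condition for the alternating full group of a purely infinite minimal pseudogroup on the Cantor set to have Kazhdan's property~$(T)$. For an arbitrary pseudogroup on the Cantor set, the same condition decides whether the alternating full group on $n$ copies of the space has property~$(T)$ for large~$n$. We verify it for products of expansive purely infinite minimal pseudogroups, for all finitely generated twisted Brin--Thompson groups other than $V$, and for boundary actions of simply transitive lattices in products of two trees of degree at least four. The theorem of Sauer and Schesler that $nV$ is Kazhdan for large $n$ is a special case.
\end{abstract}
\maketitle

\section{Introduction}

Property~$(T)$ originates in Kazhdan's work on lattices of higher rank \cite{Kazhdan}. It has since been established for several families with no ambient Lie group, among them elementary groups over finitely generated rings \cite{EJ} and automorphism groups of free groups \cite{KKN}. Topological full groups long seemed to belong to the opposite side. They are a rich source of simple groups: by Nekrashevych \cite{Nek}, the alternating full group $A(\Psi)$ of a minimal pseudogroup $\Psi$ on the Cantor set is simple, and it is finitely generated if $\Psi$ is moreover expansive. But these groups are amenable for minimal homeomorphisms \cite{JM}, and they have the Haagerup property for one-sided shifts of finite type \cite{Farley,Matui15}, a class that includes Thompson's group~$V$. Fixed point properties weaker than $(T)$, concerning actions on cube complexes, are studied for groups of dynamical origin in \cite{FWZ,MBNZ}.

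Sauer and Schesler \cite{SS} recently proved that the Brin--Thompson groups $nV$ \cite{Brin} have property~$(T)$ for all sufficiently large $n$. Their criterion, which develops an argument of Nitsche \cite{Nitsche}, is a sufficient one. It is applied by letting the number of coordinates grow, so it does not decide the matter for any given group, and they ask whether $2V$ is Kazhdan \cite[Question~1.3]{SS}. Behind this lies the general problem of recognizing from $\Psi$ whether $A(\Psi)$ is Kazhdan. We solve this problem for all purely infinite minimal pseudogroups, and up to stabilization for all pseudogroups.

Let $A_n$ be the alternating full group of the pseudogroup induced by $\Psi$ on $n$ disjoint copies of the Cantor set $X$, so that $A_1=A(\Psi)$. Besides the failure of finite generation, there are two natural obstructions to property~$(T)$ for these groups. One is a non-trivial cocycle of $\Psi$ in a \emph{tight representation}, that is, a representation of the $\mathrm C^*$-algebra of its groupoid of germs. The other is an infinite \emph{quasi-current}: a Radon measure on the space of closed subsets of $X$ with at least two points, which each element of $\Psi$ moves by a finite Hellinger distance. Precise definitions are given in Section~\ref{sec:criterion}. Our main result says that there is no further obstruction.

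\begin{theorem}\label{thm:intro}
For every pseudogroup $\Psi$ on the Cantor set, the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $A_n$ has property~$(T)$ for some $n\ge3$.
\item $A_n$ has property~$(T)$ for all sufficiently large $n$.
\item $\Psi$ is expansive, $H^1(\Psi,\pi)=0$ for every tight representation $\pi$, and every quasi-current of $\Psi$ is finite.
\end{enumerate}
If $\Psi$ is purely infinite minimal, they are also equivalent to the following.
\begin{enumerate}[label=(\alph*),start=4]
\item The simple group $A(\Psi)$ has property~$(T)$.
\end{enumerate}
\end{theorem}

The proof starts from the asymptotic argument of \cite{Nitsche,SS}, which we apply to disjoint unions of copies of $X$ in place of Cartesian powers. If (b) fails, it produces a limiting cocycle for which different copies do not interact. As in \cite{SS}, we then take weak limits. We do so in the manner of Olshanski's semigroup method for the infinite symmetric group \cite{Olshanski}, and obtain a representation of $\Psi$ by partial isometries. The new step is to show that the entire cocycle is encoded by a module map on a left ideal of the semigroup algebra of $\Psi$. This leads to an algebraic form of condition~(c), stated in Theorem~\ref{thm:criterion}, which in examples can often be checked in a few lines.

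\begin{corollary}\label{cor:intro}
The following simple groups have property~$(T)$.
\begin{enumerate}[label=(\roman*)]
\item The group $A(\Psi_1\times\Psi_2)$, for any two expansive purely infinite minimal pseudogroups $\Psi_1,\Psi_2$.
\item Every finitely generated twisted Brin--Thompson group $SV_G$ with $|S|\ge2$. This includes $nV$ for all $n\ge2$.
\item The alternating full group of $\Lambda\curvearrowright\partial Y_1\times\partial Y_2$, where $Y_1,Y_2$ are regular trees of finite degrees at least four and $\Lambda\le\Aut(Y_1)\times\Aut(Y_2)$ is simply transitive on the vertices of $Y_1\times Y_2$.
\end{enumerate}
\end{corollary}

Part~(i) covers the products of shifts of finite type studied by Matui \cite{Matui16}. In~(iii) the lattice may be irreducible, as in the constructions of Burger and Mozes \cite{BM}. Combining~(ii) with \cite[Theorem~B and Corollary~G]{BZ}, we see that every finitely generated group is a quasi-retract of a simple Kazhdan group containing it, and that for each $n\ge2$ there is a simple Kazhdan group of type $\mathrm F_{n-1}$ but not $\mathrm F_n$.

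Condition~(c) does not imply~(d) for all pseudogroups, see Example~\ref{ex:linear}. That example has a fixed point, and we have not been able to settle the following intermediate case.

\begin{question}
Does (c) imply (d) for minimal pseudogroups that are not purely infinite?
\end{question}

\section{The Kazhdan criterion for full groups}\label{sec:criterion}

This section fixes the terminology and states the algebraic criterion. Throughout, $X$ is a Cantor set, partitions are finite and consist of clopen sets, and Hilbert spaces are real. We use freely that a countable group has property~$(T)$ if and only if each of its affine isometric actions on a Hilbert space has a fixed point, or equivalently bounded orbits \cite[Chapter~2]{BHV}.

\begin{definition}
A \emph{pseudogroup} on $X$ is a countable set $\Psi$ of homeomorphisms $s\colon\dom s\to\ran s$ between clopen subsets of $X$ that contains the identity map $e_U$ of every clopen set $U$ and is closed under products, inverses and disjoint unions. Here the product is composition on the largest possible domain, and $s\sqcup t$ is defined if $s,t$ have disjoint domains and disjoint ranges. We call $\Psi$
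\begin{enumerate}[label=(\roman*)]
\item \emph{expansive} if a finite subset generates it under products and disjoint unions;
\item \emph{purely infinite minimal} if for every non-empty clopen set $U$ there is $s\in\Psi$ with $\dom s=X$ and $\ran s\subseteq U$.
\end{enumerate}
\end{definition}

In the language of \cite{Nek,Matui15}, $\Psi$ is the set of compact open bisections of an effective ample groupoid, not necessarily Hausdorff, and (i), (ii) are reformulations of the notions used there.

\begin{notation}
Put $X_\infty=X\times\N$ and $X_n=X\times\{1,\dots,n\}$. The sets $X\times\{i\}$ are the \emph{sheets}, and $X$ is identified with the first sheet. If $\sigma$ is a homeomorphism between compact open subsets of $X_\infty$, its \emph{entry} $\sigma_{ji}$ is the partial map of $X$ describing the part of $\sigma$ that goes from sheet $i$ to sheet $j$. Let $\Psi_\infty$ consist of those $\sigma$ with all entries in $\Psi$, and let $\Psi_n$ be its restriction to $X_n$.

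Given $u_1,u_2,u_3\in\Psi_\infty$ with a common domain and disjoint ranges, the homeomorphism of $X_\infty$ that acts by $u_1x\mapsto u_2x\mapsto u_3x\mapsto u_1x$ and fixes all other points is a \emph{$3$-cycle}, with \emph{legs} $\ran u_i$. For $O\subseteq X_\infty$ open, let $A(O)$ be the group generated by the $3$-cycles with legs in $O$. We write
\[
A_I=A(X\times I),\qquad A_n=A(X_n),\qquad A_\infty=A(X_\infty),\qquad A(\Psi)=A_1.
\]
The group $\Alt(I)$ of finitely supported even permutations of the sheets indexed by $I\subseteq\N$ is a subgroup of $A_I$. For $s\in\Psi$ and distinct $i,j,k$, let $c_{ijk}(s)$ be the $3$-cycle $(x,i)\mapsto(x,j)\mapsto(sx,k)\mapsto(x,i)$, where $x\in\dom s$.
\end{notation}

\begin{lemma}\label{lem:extend}
Let $\sigma,u_1,u_2\in\Psi_\infty$ have the same domain. Suppose that $\dom\sigma\cup\ran\sigma$, $\ran u_1$ and $\ran u_2$ are disjoint subsets of an open set $O$. Then $\sigma$ extends to an element of $A(O)$.
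\end{lemma}
\begin{proof}
Apply first the $3$-cycle $x\mapsto u_1x\mapsto u_2x$ and then the $3$-cycle $u_1x\mapsto\sigma x\mapsto u_2x$.
\end{proof}

The next lemma is a variant of Nekrashevych's finite generation theorem \cite{Nek}, and we follow his commutator argument.

\begin{lemma}\label{lem:fg}
For $n\ge5$, the group $A_n$ is generated by its subgroups $A_I$ with $|I|=5$. If $\Psi$ is expansive, then $A_5$ is finitely generated.
\end{lemma}
\begin{proof}
Every $3$-cycle is a product of $3$-cycles each of whose legs lies in a single sheet. This gives the first assertion.

For $s,t\in\Psi$, the group $\langle c_{123}(s),c_{345}(t)\rangle$ acts as $\Alt(5)$ on each of the tuples
\[
\bigl((x,1),(x,2),(sx,3),(sx,4),(tsx,5)\bigr),\qquad x\in\dom(ts),
\]
and through a cyclic group on every other orbit. Its commutator subgroup is therefore the copy of $\Alt(5)$ that permutes the entries of these tuples and fixes everything else. In particular, it contains $c_{125}(ts)$ and the $3$-cycle $(x,1)\mapsto(sx,3)\mapsto(tsx,5)$. The same holds after any permutation of the indices.

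Let $L\le A_5$ be generated by the elements $c_{ijk}(s)$ with $s$ in a finite set witnessing expansivity. Since $c_{ijk}(s\sqcup t)=c_{ijk}(s)c_{ijk}(t)$, the previous paragraph shows that $L$ contains $c_{ijk}(s)$ for every $s\in\Psi$, and then every $3$-cycle whose legs lie in three different sheets. Finally, consider a $3$-cycle whose legs $W_1,W_2,W_3$ each lie in one sheet. Choose copies $W_4,W_5$ of $W_1$ in two further sheets. The cycles $(W_a\,W_4\,W_5)$, $a=1,2,3$, belong to $L$ and generate the alternating group on the five sets. Hence $L=A_5$.
\end{proof}

Let $R$ be the real algebra whose basis is the set of non-empty elements of $\Psi$, with the product of $\Psi$ and with the empty map read as $0$. It has the unit $1=e_X$ and the involution $s^*=s^{-1}$. We stress that $s\sqcup t$ is \emph{not} identified with $s+t$. Let $J$ be the kernel of the linear map $R\to C(X)$ that sends $s$ to the indicator function of $\ran s$. It is a left ideal and plays the role of the augmentation ideal. For $s\in\Psi$ and a partition $\cP$ of $X$, it contains
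\[
D_s=s-e_{\ran s}\qquad\text{and}\qquad Q_\cP=1-\sum_{U\in\cP}e_U.
\]
If $\ran s$ is a union of cells of $\cP$, then $s=D_s+e_{\ran s}Q_\cP+\sum_{U\in\cP,\,U\subseteq\ran s}e_U$. Applying this to all terms of an element of $J$, with one sufficiently fine $\cP$, we see that
\begin{equation}\label{eq:span}
J\text{ is spanned by the $D_s$ and the $e_VQ_\cP$, where $V$ is a union of cells of $\cP$.}
\end{equation}
We also have
\begin{gather}
D_{st}=e_{\ran st}D_s+sD_t,\label{eq:D}\\
Q_{\cP\vee\cP'}=Q_\cP+Q_{\cP'}-Q_\cP Q_{\cP'},\qquad Q_\cP Q_{\cP\vee\cP'}=Q_\cP,\label{eq:join}\\
Q_\cP\, a=Q_\cP\, a\,Q_{\cP'}\quad\text{for $a\in R$ and all sufficiently fine $\cP'$.}\label{eq:fine}
\end{gather}
For the last identity, note that $Q_\cP se_U=0$ whenever $\ran(se_U)$ lies in a cell of $\cP$.

\begin{definition}
A \emph{representation} of $\Psi$ is a unital $*$-homomorphism $\pi\colon R\to B(H)$, where $H$ is a Hilbert space. A \emph{module map} is a linear map $\varphi\colon J\to H$ with $\varphi(ra)=\pi(r)\varphi(a)$ for $r\in R$ and $a\in J$. It is \emph{inner} if there is $\xi\in H$ with $\varphi(a)=\pi(a)\xi$ for all $a\in J$. We say that $\Psi$ has the \emph{extension property} if every module map, for every representation, is inner.
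\end{definition}

\begin{definition}
A representation $\pi$ is \emph{tight} (cf.~\cite{Exel}) if $\pi(Q_\cP)=0$ for all $\cP$, or equivalently if $\pi(s\sqcup t)=\pi(s)+\pi(t)$ for all disjoint unions. A \emph{cocycle} for a tight representation is a map $c\colon\Psi\to H$ with
\[
c(st)=\pi(e_{\ran st})c(s)+\pi(s)c(t).
\]
This implies $c(e_U)=0$ and $c(e_Us)=\pi(e_U)c(s)$, and hence $c(s\sqcup t)=c(s)+c(t)$. We write $H^1(\Psi,\pi)=0$ if every cocycle is of the form $c(s)=\pi(D_s)\xi$.
\end{definition}

\begin{definition}
Let $\cK=\cK(X)$ be the space of closed subsets of $X$ with at least two points, with the Hausdorff topology. It is exhausted by the compact open sets
\[
\cK_\cP=\{K\in\cK: K\text{ is not contained in a cell of }\cP\}.
\]
The \emph{Hellinger distance} of two $\sigma$-finite measures $f^2\nu$ and $f'^2\nu$, where $f,f'\ge0$, is $h(f^2\nu,f'^2\nu)=\|f-f'\|_{L^2(\nu)}\in[0,\infty]$. It does not depend on $\nu$. A \emph{quasi-current} of $\Psi$ is a Radon measure $m$ on $\cK$ with
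\[
h\bigl(s_*(m|_{\cK(\dom s)}),\,m|_{\cK(\ran s)}\bigr)<\infty\qquad\text{for all }s\in\Psi.
\]
\end{definition}

The name alludes to the subset currents of Kapovich and Nagnibeda \cite{KN}, which are the invariant Radon measures on $\cK$ for the boundary action of a free group.

\begin{theorem}[Kazhdan criterion]\label{thm:criterion}
The groups $A_n$ have property~$(T)$ for all sufficiently large $n$ if and only if $\Psi$ is expansive and has the extension property.
\end{theorem}

Sufficiency is proved in Sections~\ref{sec:limit} and~\ref{sec:infinity}, and necessity in Section~\ref{sec:converse}. The following lemma is used whenever we verify the extension property.

\begin{lemma}\label{lem:vanish}
Let $\varphi\colon J\to H$ be a module map with $\varphi(Q_\cP)=0$ for all $\cP$. Then $\varphi$ takes values in the tight subrepresentation $H_0=\bigcap_\cP\ker\pi(Q_\cP)$, and $c(s)=\varphi(D_s)$ is a cocycle. If every element of $\Psi$ agrees locally with products of elements on which $c$ vanishes, then $\varphi=0$.
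\end{lemma}
\begin{proof}
By \eqref{eq:fine}, the space $H_0$ is invariant, and $\pi(Q_\cP)\varphi(a)=\pi(Q_\cP a)\varphi(Q_{\cP'})=0$. The cocycle identity follows from \eqref{eq:D}. The zero set of $c$ contains every $e_U$ and is closed under products and disjoint unions. Under the last hypothesis it is therefore all of $\Psi$, and \eqref{eq:span} gives $\varphi=0$.
\end{proof}

\section{A limiting cocycle}\label{sec:limit}

In this section and the next, $\Psi$ is expansive and we assume that infinitely many $A_n$ fail to have property~$(T)$. The present section adapts the counting argument of \cite{Nitsche} and \cite[Section~3]{SS}. It rests on the following theorem of Mok, Korevaar--Schoen and Shalom \cite{Mok,KS,Shalom}.

\begin{theorem}\label{thm:harmonic}
Let $\mu$ be a finitely supported symmetric probability measure on a group $\Gamma$ whose support generates $\Gamma$. If $\Gamma$ does not have property~$(T)$, then it has an affine isometric action on a Hilbert space without fixed points but with a \emph{harmonic} point, that is, a point $o$ with $\sum_g\mu(g)\,go=o$.
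\end{theorem}

By Lemma~\ref{lem:fg}, the group $A_5$ has a finite symmetric generating set $T$. We choose it invariant under conjugation by all permutations of the five sheets. It then has a well-defined copy $T_I\subseteq A_I$ for each five-element set $I\subseteq\N$. Given a group cocycle $b$, we write $q_I=\frac1{|T|}\sum_{t\in T_I}b(t)$.

\begin{proposition}\label{prop:limit}
There are an orthogonal representation $\lambda$ of $A_\infty$ on a Hilbert space $\cH$ without non-zero invariant vectors and a cocycle $b\colon A_\infty\to\cH$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The cocycle $b$ vanishes on $\Alt(\N)$, and $\frac1{|T|}\sum_{t\in T}\|b(t)\|^2=1$.
\item If $I$ is finite, $|I|\ge5$ and $g\in A_I$, then $\lambda(A_{\N\setminus I})$ fixes $b(g)$.
\item If $|I|=|I'|=5$ and $|I\cap I'|=1$, then $\langle q_I,q_{I'}\rangle\le0$.
\end{enumerate}
\end{proposition}
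\begin{proof}
Let $n\ge12$ be such that $A_n$ is not Kazhdan. Apply Theorem~\ref{thm:harmonic} to the average of the uniform measures on the sets $T_I\subseteq A_n$. This measure is invariant under conjugation by $\Alt(n)$, so the convex set of harmonic points is $\Alt(n)$-invariant and contains a point $o$ fixed by $\Alt(n)$. Let $\lambda_n$ be the linear part of the action and put $b_n(g)=go-o$. Then $b_n(wgw^{-1})=\lambda_n(w)b_n(g)$ for $w\in\Alt(n)$. As $o$ is not fixed by $A_n$, the cocycle $b_n$ does not vanish on $T$, and we rescale it so that the normalization in~(i) holds.

For this cocycle, $\langle q_I,q_{I'}\rangle$ depends only on $j=|I\cap I'|$. Call it $a_j$, and note that $|a_j|\le1$. Harmonicity says that $\sum_Iq_I=0$, so $\sum_{j=0}^5\binom5j\binom{n-5}{5-j}a_j=0$. Division by $\binom{n-5}4$ gives
\begin{equation}\label{eq:count}
\tfrac{n-9}5\,a_0+5a_1=O(1/n).
\end{equation}
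Since $T_I$ is symmetric, $q_I=\frac1{2|T|}\sum_{t\in T_I}(1-\lambda_n(t))^*b_n(t)$. For commuting $t,u$ we have $(1-\lambda_n(u))b_n(t)=(1-\lambda_n(t))b_n(u)$. Hence, for disjoint $I,I'$,
\[
a_0=\frac1{4|T|^2}\sum_{t\in T_I}\sum_{u\in T_{I'}}\|(1-\lambda_n(u))b_n(t)\|^2\ge0.
\]
Now \eqref{eq:count} shows that $a_0\to0$ and $\limsup a_1\le0$ as $n\to\infty$.

Each $g\in A_\infty$ is a fixed word in the sets $T_I$, so $\|b_n(g)\|$ is bounded in $n$. An ultraproduct of the pairs $(\lambda_n,b_n)$ along a non-principal ultrafilter is thus a representation $\lambda$ of $A_\infty$ with a cocycle $b$ that satisfies (i) and~(iii). Moreover, $\lambda(u)b(t)=b(t)$ for $t\in T_I$ and $u\in T_{I'}$ whenever $I\cap I'=\emptyset$. This gives~(ii) for generators $g$ of $A_I$. It follows for all $g\in A_I$ because the fixed space of $\lambda(A_{\N\setminus I})$ is $\lambda(A_I)$-invariant.

Finally, the projection of $b$ to the invariant vectors is a homomorphism. It vanishes because $A_\infty$ is generated by torsion elements, so we may discard the invariant vectors.
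\end{proof}

\section{The pseudogroup at infinity}\label{sec:infinity}

We now turn the pair $(\lambda,b)$ into a representation of $\Psi$ and a module map. For a compact open set $U\subseteq X_\infty$, let $p_U$ be the orthogonal projection onto the fixed space of $\lambda(A(X_\infty\setminus U))$. Then $p_\emptyset=0$, $p_U\le p_V$ for $U\subseteq V$, and $\lambda(g)p_U=p_{gU}\lambda(g)$. Proposition~\ref{prop:limit}(ii) says that
\begin{equation}\label{eq:local}
p_{X\times I}\,b(g)=b(g)\qquad\text{for }g\in A_I,\ 5\le|I|<\infty.
\end{equation}

\begin{lemma}\label{lem:trivial}
If $g\in A_\infty$ is the identity on $U$, then $\lambda(g)p_U=p_U\lambda(g)=p_U$ and $p_Ub(g)=0$.
\end{lemma}
\begin{proof}
Write $g$ as a product of $3$-cycles with legs in a compact open set $Z\supseteq U$. Let $k$ be a $3$-cycle with one leg equal to $U$ and the other two disjoint from $Z$. Then $k$ commutes with $g$, and $kZ$ is disjoint from $U$. So $g=kgk^{-1}\in A(X_\infty\setminus U)$, which gives the first assertion. On this group $p_Ub$ is a homomorphism, and it vanishes on the generators because they have finite order.
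\end{proof}

\begin{lemma}\label{lem:meet}
For all compact open sets $U,V$ we have $p_Up_V=p_{U\cap V}$.
\end{lemma}
\begin{proof}
Let $v\in p_V\cH$. By Lemma~\ref{lem:extend}, there is $g_k\in A(X_\infty\setminus U)$ that moves $V\setminus U$ off $X_k$. Any given element of $A(X_\infty\setminus(U\cap V))$ lies in $A(X_\infty\setminus g_kV)$ for large $k$, and then it fixes $\lambda(g_k)v$. Hence a weak cluster point $v'$ of the sequence $\lambda(g_k)v$ lies in $p_{U\cap V}\cH$. Since $p_U\lambda(g_k)v=p_Uv$ for all $k$, we get $p_Uv=p_Uv'=v'$. Therefore $p_Up_V=p_{U\cap V}p_Up_V=p_{U\cap V}$.
\end{proof}

\begin{definition}
For $\sigma\in\Psi_\infty$, choose an extension $g\in A_\infty$ by Lemma~\ref{lem:extend} and put
\[
\rho(\sigma)=p_{\ran\sigma}\lambda(g)=\lambda(g)p_{\dom\sigma},\qquad\beta(\sigma)=p_{\ran\sigma}b(g).
\]
\end{definition}

Any other extension has the form $kg$ with $k$ trivial on $\ran\sigma$, so both are well defined by Lemma~\ref{lem:trivial}. We have $\rho(e_U)=p_U$, $\beta(e_U)=0$ and $\rho(\sigma^{-1})=\rho(\sigma)^*$. Lemma~\ref{lem:meet} gives
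\begin{equation}\label{eq:beta}
\rho(\sigma\tau)=\rho(\sigma)\rho(\tau),\qquad\beta(\sigma\tau)=p_{\ran\sigma\tau}\,\beta(\sigma)+\rho(\sigma)\beta(\tau).
\end{equation}
In particular, $\rho$ restricts to a representation of $\Psi$ on $H=p_X\cH$.

We call $\sigma,\tau\in\Psi_\infty$ \emph{independent} if no sheet meets both $\dom\sigma\cup\ran\sigma$ and $\dom\tau\cup\ran\tau$.

\begin{lemma}\label{lem:independent}
If $\sigma$ and $\tau$ are independent, then $\beta(\sigma\sqcup\tau)=\beta(\sigma)+\beta(\tau)$.
\end{lemma}
\begin{proof}
Choose disjoint finite sets $I,I'$, each with at least five elements, that contain the indices of the sheets met by $\sigma$ and $\tau$, respectively. If they are large enough, then $\sigma,\tau$ extend to elements $g\in A_I$ and $g'\in A_{I'}$. The product $gg'$ extends $\sigma\sqcup\tau$, and $b(gg')=b(g)+b(g')$ by Proposition~\ref{prop:limit}(ii). By \eqref{eq:local} and Lemma~\ref{lem:meet}, the projection $p_{\ran\sigma\cup\ran\tau}$ sends $b(g)$ to $\beta(\sigma)$ and $b(g')$ to $\beta(\tau)$.
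\end{proof}

The representation $\rho$ need not be tight, and $\beta$ records what happens when pieces from different sheets are merged into one sheet. To capture this, we call a finite family $\bs=(s_1,\dots,s_k)$ in $\Psi$ with pairwise disjoint ranges a \emph{row}. Its \emph{range} is $V=\bigcup_l\ran s_l$, and we put
\[
D_\bs=s_1+\dots+s_k-e_V\in J.
\]
A \emph{realization} of $\bs$ is a map $\sigma\in\Psi_\infty$ of the form $(x,i_l)\mapsto(s_lx,1)$, with distinct indices $i_1,\dots,i_k$. Two realizations differ by precomposition with some $w\in\Alt(\N)$, and $b(gw)=b(g)$ for all $g$. So $\beta(\bs):=\beta(\sigma)$ depends neither on the realization nor on the order of the row. For rows with one term it agrees with the earlier definition.

\begin{lemma}\label{lem:rows}
If the rows $\bs_1,\dots,\bs_m$ have pairwise disjoint ranges $V_1,\dots,V_m$, then their concatenation satisfies
\[
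\beta(\bs_1,\dots,\bs_m)=\beta(\bs_1)+\dots+\beta(\bs_m)+\beta(e_{V_1},\dots,e_{V_m}).
\]
\end{lemma}
\begin{proof}
We replace the rows $\bs_l$ by $(e_{V_l})$ one at a time. It thus suffices to show that $\beta(\bs,\bt)-\beta(e_V,\bt)=\beta(\bs)$, where $\bs$ has range $V$ and the range of $\bt$ is disjoint from $V$. Choose realizations $\sigma,\sigma',\tau$ of $\bs,(e_V),\bt$ that use pairwise disjoint sets of indices, and put $\delta=\sigma'^{-1}\sigma$. Then $\delta$ and $e_{\dom\tau}$ are independent, $\ran\delta=\dom\sigma'$, and
\[
\sigma=\sigma'\delta,\qquad\sigma\sqcup\tau=(\sigma'\sqcup\tau)(\delta\sqcup e_{\dom\tau}).
\]
From \eqref{eq:beta}, Lemma~\ref{lem:independent} and $\beta(\delta)=p_{\dom\sigma'}\beta(\delta)$ we obtain
\[
\beta(\sigma\sqcup\tau)-\beta(\sigma'\sqcup\tau)=\rho(\sigma'\sqcup\tau)\beta(\delta)=\rho(\sigma')\beta(\delta)=\beta(\sigma)-\beta(\sigma').
\]
This is the claim, since $\beta(\sigma')=\beta(e_V)=0$.
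\end{proof}

\begin{proposition}\label{prop:module}
There is a module map $\varphi\colon J\to H$ with $\varphi(D_\bs)=\beta(\bs)$ for every row $\bs$.
\end{proposition}
\begin{proof}
By \eqref{eq:span}, the elements $D_\bs$ span $J$. We first show that every linear relation among them also holds among the vectors $\beta(\bs)$. Given finitely many rows, choose a partition $\cP$ such that the ranges of all their terms are unions of cells. For a union $V$ of cells, let $z(V)$ be the value of $\beta$ on the row $(e_U)_{U\in\cP,\,U\subseteq V}$. On the span of those basis elements $s$ of $R$ whose range is a union of cells, define a linear map by $\varphi_\cP(s)=\beta(s)-z(\ran s)$. Let $\bs=(s_1,\dots,s_k)$ be one of the given rows, with range $V$, and put $V_l=\ran s_l$. Two applications of Lemma~\ref{lem:rows} give
\[
\varphi_\cP(D_\bs)=\sum_l\beta(s_l)+z(V)-\sum_lz(V_l)=\sum_l\beta(s_l)+\beta(e_{V_1},\dots,e_{V_k})=\beta(\bs).
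\]
Hence $\varphi$ exists as a linear map. For $t\in\Psi$, put $t\bs=(ts_1,\dots,ts_k)$. Then $tD_\bs=D_{t\bs}-D_{te_V}$, while $\rho(t)\beta(\bs)=\beta(t\bs)-\beta(te_V)$ by \eqref{eq:beta}. So $\varphi$ is a module map.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:criterion}]
Suppose that $\Psi$ has the extension property. We derive a contradiction from the standing assumption of Section~\ref{sec:limit}. By Proposition~\ref{prop:module}, there is $\xi\in H$ with $\beta(\bs)=\rho(D_\bs)\xi$ for every row.

\subsubsection*{Step 1: The vector $\xi$ determines the cocycle}
Let $\iota_k$ be the map $(x,1)\mapsto(x,k)$, and put $\xi_k=\rho(\iota_k)\xi\in p_{X\times\{k\}}\cH$. For $\sigma\in\Psi_\infty$, define
\[
\beta_0(\sigma)=\sum_{k\in\N}\bigl(\rho(\sigma)-p_{\ran\sigma}\bigr)\xi_k.
\]
By Lemma~\ref{lem:meet}, the $k$-th term vanishes unless the $k$-th sheet meets $\dom\sigma\cup\ran\sigma$. So the sum is finite, and $\beta_0$ is additive on independent maps. By the computation \eqref{eq:D}, it also satisfies \eqref{eq:beta}. The set $\mathcal Z=\{\sigma:\beta(\sigma)=\beta_0(\sigma)\}$ is therefore closed under products and under unions of independent maps. Applying \eqref{eq:beta} to $\sigma^{-1}\sigma$ shows that it is closed under inverses.

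If $\sigma$ realizes the row $\bs$, then $\beta_0(\sigma)=\rho(D_\bs)\xi=\beta(\sigma)$. Thus $\mathcal Z$ contains every map with range in the first sheet. It then contains each $\iota_k$, and hence every map whose range lies in a single sheet.

Now let $\sigma\in\Psi_\infty$ be arbitrary. Place a copy $W_{ij}$ of each non-empty set $\dom\sigma_{ji}$ on a sheet of its own that is not met by $\sigma$. Let $\tau\colon\bigsqcup W_{ij}\to\dom\sigma$ send $W_{ij}$ identically to $\dom\sigma_{ji}\times\{i\}$. Grouping the $W_{ij}$ by $i$ expresses $\tau$ as a union of pairwise independent maps, each with range in a single sheet. Grouping them by $j$ does the same for $\sigma\tau$. Hence $\sigma=(\sigma\tau)\tau^{-1}\in\mathcal Z$.

Put $I=\{1,\dots,5\}$ and $\eta=\xi_1+\dots+\xi_5$. Together with \eqref{eq:local}, we conclude that
\[
b(t)=\beta(t|_{X_5})=\lambda(t)\eta-\eta\qquad\text{for }t\in T.
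\]

\subsubsection*{Step 2: The barycenter $q_I$ is orthogonal to $\eta$}
Fix $i\in I$, and choose $w\in\Alt(\N)$ with $w(i)=i$ and $wI\cap I=\{i\}$. Then $q_{wI}=\lambda(w)q_I$. Proposition~\ref{prop:limit}(iii), equation~\eqref{eq:local} and Lemmas~\ref{lem:trivial} and~\ref{lem:meet} give
\[
0\ge\langle p_{X\times I}q_I,\,p_{X\times wI}q_{wI}\rangle=\langle q_I,\,p_{X\times\{i\}}\lambda(w)q_I\rangle=\|p_{X\times\{i\}}q_I\|^2.
\]
So $q_I\perp\xi_i$ for all $i\in I$. Since $(\lambda(t)-1)^*b(t)=-b(t^{-1})-b(t)$, we arrive at the contradiction
\[
1=\frac1{|T|}\sum_{t\in T}\langle(\lambda(t)-1)\eta,\,b(t)\rangle=-2\langle\eta,q_I\rangle=0.\qedhere
\]
\end{proof}

\section{The two obstructions}\label{sec:converse}

In this section we show that property~$(T)$ implies condition~(c) of Theorem~\ref{thm:intro}, and that (c) implies the extension property. We then remove the stabilization in the purely infinite case.

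\begin{lemma}\label{lem:hellinger}
Let a countable Kazhdan group $\Gamma$ act on a second countable locally compact space, and let $m$ be a Radon measure with $h(g_*m,m)<\infty$ for all $g\in\Gamma$. Then there is an invariant Radon measure $m'$ with $h(m,m')<\infty$.
\end{lemma}
\begin{proof}
Write $m=f^2\nu$ with $f\ge0$ and $\nu$ finite and quasi-invariant. Let $\kappa$ be the Koopman representation on $L^2(\nu)$, extended by the same formula to all measurable functions. Then $g\mapsto\kappa(g)f-f$ is a cocycle with values in $L^2(\nu)$. So $f-u$ is $\kappa$-invariant for some $u\in L^2(\nu)$, and $m'=(f-u)^2\nu$ is as required.
\end{proof}

\begin{proposition}\label{prop:necessary}
If $A_n$ has property~$(T)$ for some $n\ge3$, then $\Psi$ satisfies~(c).
\end{proposition}
\begin{proof}
The group $A_n$ has a finite symmetric generating set. We have $(gg')_{ki}=\bigsqcup_jg_{kj}g'_{ji}$, and each $s\in\Psi$ is an entry of $c_{123}(s)$. So the entries of the generators witness that $\Psi$ is expansive.

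Let $c$ be a cocycle for a tight representation $\pi$ on $H$. Since $\pi$ and $c$ are additive on disjoint unions, the formula
\[
(g\cdot v)_j=\sum_{i=1}^n\bigl(\pi(g_{ji})v_i+c(g_{ji})\bigr)
\]
defines an affine isometric action of $A_n$ on $H^n$. Let $v$ be a fixed point. Take $g=c_{123}(s)$ and apply $\pi(e_{\ran s})$ to the third coordinate. This gives $\pi(e_{\ran s})v_3=\pi(s)v_2+c(s)$. The case $s=1$ shows that $v_2=v_3$, and so $c(s)=\pi(D_s)(-v_2)$.

Let $m$ be a quasi-current, and let $\tilde m$ be the Radon measure on $\cK(X_n)$ obtained by placing a copy of $m$ on each sheet. For $g\in A_n$, the sets $\cK(\ran g_{ji}\times\{j\})$ cover $\cK(X_n)$ up to a compact set. On each of them, $g_*\tilde m$ and $\tilde m$ are at finite Hellinger distance. So $h(g_*\tilde m,\tilde m)<\infty$, and Lemma~\ref{lem:hellinger} provides an $A_n$-invariant Radon measure $m'$ with $h(\tilde m,m')<\infty$. It remains to show that $m'(\cK(X))<\infty$.

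Let $Y\subseteq\cK(X_n)$ be the compact set of those $K$ that meet both the first and the second sheet. Given a partition $\cP$ of $X$, let $V$ be a uniformly random union of its cells. For each $K\in\cK_\cP$, the element $c_{123}(e_V)$ maps $K$ into $Y$ with probability at least $1/2$. By invariance, $m'(\cK_\cP)\le2m'(Y)$. This bound does not depend on $\cP$.
\end{proof}

\begin{proposition}\label{prop:extension}
If $\Psi$ satisfies~(c), then it has the extension property.
\end{proposition}
\begin{proof}
Let $\varphi\colon J\to H$ be a module map for a representation $\pi$. Let $\cK^+$ be the compact space of all non-empty closed subsets of $X$. The indicator functions of the sets $\{K\in\cK^+:K\subseteq U\}$, for $U$ non-empty and clopen, multiply like the $e_U$ and separate points. They are linearly independent, as one sees by evaluating a linear combination at a maximal $U$ that occurs in it. The span of the $e_U$ is thus identified with the algebra of locally constant functions on $\cK^+$. So $\pi$ determines a projection-valued measure $E$ on $\cK^+$. It satisfies $E(\cK_\cP)=\pi(Q_\cP)$, and $\pi(s)E(B)\pi(s)^*=E(sB)$ for Borel sets $B\subseteq\{K:K\subseteq\dom s\}$. For $v\in H$, put $m_v=\|E(\cdot)v\|^2$. Disintegrating $H$ over $\cK^+$ and using the triangle inequality in each fibre, we get $h(m_v,m_{v'})\le\|v-v'\|$.

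Put $\xi_\cP=\varphi(Q_\cP)$. If $\cP'$ refines $\cP$, then $\pi(Q_\cP)\xi_{\cP'}=\xi_\cP$. Hence there is a Radon measure $m$ on $\cK$ with $m|_{\cK_\cP}=m_{\xi_\cP}$ for all $\cP$. Fix $s\in\Psi$ and $\cP$. For sufficiently fine $\cP'$, equation~\eqref{eq:fine} gives
\[
\pi(Q_\cP)\varphi(D_s)=\pi(Q_\cP s)\xi_{\cP'}-\pi(Q_\cP e_{\ran s})\xi_{\cP'}.
\]
The measures associated with the two vectors on the right are the restrictions to $\cK_\cP$ of $s_*(m|_{\cK(\dom s)})$ and $m|_{\cK(\ran s)}$. Their Hellinger distance is at most $\|\varphi(D_s)\|$, whatever $\cP$ is. So $m$ is a quasi-current, and it is finite by~(c).

It follows that the net $(\xi_\cP)$, which has orthogonal increments, converges to a vector $\xi$ with $\pi(Q_\cP)\xi=\xi_\cP$ for all $\cP$. After subtracting the inner map of $\xi$, we have $\varphi(Q_\cP)=0$ for all $\cP$. By Lemma~\ref{lem:vanish} and~(c), there is $\xi'\in H_0$ with $\varphi(D_s)=\pi(D_s)\xi'$ for all $s$. By \eqref{eq:span}, the map $\varphi$ is the inner map of $\xi'$.
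\end{proof}

\begin{lemma}\label{lem:descent}
Let $\Psi$ be purely infinite minimal, and let $W\subseteq X$ be a non-empty clopen set. If $A(W)$ has property~$(T)$, then so does $A(X)$.
\end{lemma}
\begin{proof}
Every non-empty clopen set contains two disjoint copies of $X$. So by Lemma~\ref{lem:extend}, an element $s\in\Psi$ extends to an element of $A(O)$ whenever $O$ is clopen and $\dom s\cup\ran s\subsetneq O$. Given a clopen set $O\ne X$, choose a non-empty clopen $W'\subseteq W$ with $O\cup W'\ne X$, and extend an element of $\Psi$ that maps $O$ into $W'$. This shows that $A(O)$ is conjugate into $A(W)$. Hence $A(O)$ has bounded orbits in every affine isometric action of $A(X)$ on a Hilbert space.

Choose a partition $X=Z_0\sqcup Z_1\sqcup Z_2$ into non-empty sets. Choose $u\in\Psi$ with domain $X$ that is the identity off $Z_0$ and satisfies $uZ_0\subsetneq Z_0$. Put $L_0=A(\ran u)$, and $L_i=A(X\setminus Z_i)$ for $i=1,2$. It suffices to prove that
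\[
A(X)=(L_1\cup L_2)\,L_0\,L_1.
\]
Let $g\in A(X)$. Choose a non-empty clopen $U\subseteq Z_0$ such that $gU$ is a proper subset of one of $Z_0,Z_1,Z_2$. Then $Z_0\cup gU\subsetneq X\setminus Z_i$ for some $i\in\{1,2\}$. There is $k\in L_1$ with $kZ_0\subseteq U$, and there is $k'\in L_i$ that agrees with $gk$ on $Z_0$. The element $g'=k'^{-1}gk$ is the identity on $Z_0$. Conjugation by $u$, followed by extension by the identity, is a homomorphism $A(X)\to L_0$, and it fixes $g'$. Thus $g'\in L_0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:intro} and~\ref{thm:criterion}]
Clearly (b) implies~(a), and (a) implies~(c) by Proposition~\ref{prop:necessary}. By Proposition~\ref{prop:extension}, condition~(c) implies that $\Psi$ is expansive and has the extension property. By Section~\ref{sec:infinity}, this implies~(b).

Let $\Psi$ be purely infinite minimal. For every $n$, some element of $\Psi_n$ maps $X_n$ onto a clopen set $W\subseteq X$, so that $A(W)\cong A_n$. Hence (b) implies~(d) by Lemma~\ref{lem:descent}. The pseudogroup $\Psi_3$ is also purely infinite minimal. The same lemma, applied to $\Psi_3$ and the first sheet, shows that (d) implies~(a).
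\end{proof}

\section{Applications}\label{sec:applications}

The three parts of Corollary~\ref{cor:intro} rest on one observation, which is familiar from the cohomology of product groups, cf.~\cite{Shalom}. If $\varphi$ is a module map and $a,a'\in J$ commute, then
\begin{equation}\label{eq:commute}
\pi(a)\varphi(a')=\pi(a')\varphi(a).
\end{equation}
Call $\Delta\in J$ \emph{regular} if $\pi(\Delta)$ is invertible for every representation $\pi$. For such $\Delta$, we can arrange that $\varphi(\Delta)=0$ by subtracting the inner map of $\pi(\Delta)^{-1}\varphi(\Delta)$. Once $\varphi(\Delta)=0$, equation~\eqref{eq:commute} shows that $\varphi$ vanishes on every element of $J$ that commutes with~$\Delta$.

\subsection{Products}
A probability measure $\mu$ on $X$ is \emph{invariant} if $\mu(\dom s)=\mu(\ran s)$ for all $s\in\Psi$. A purely infinite minimal pseudogroup has no such measure.

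\begin{lemma}\label{lem:gap}
If $\Psi$ has no invariant probability measure, then $J$ contains a regular element.
\end{lemma}
\begin{proof}
Let $a_1,a_2,\dots$ span $J$, and put $\Delta_k=\sum_{i\le k}a_i^*a_i\in J$. If no $\Delta_k$ is regular, there are representations $\pi_k$ and unit vectors $v_k$ with $\pi_k(a)v_k\to0$ for all $a\in J$. Along a subsequence, $\mu(U)=\lim_k\|\pi_k(e_U)v_k\|^2$ exists for every clopen set $U$. The function $\mu$ is additive because $e_{U\sqcup V}-e_U-e_V\in J$. It is invariant because $D_s\in J$ and $s^*s=e_{\dom s}$. So it extends to an invariant probability measure.
\end{proof}

Let $\Psi_1,\Psi_2$ now denote two pseudogroups. Their product $\Psi_1\times\Psi_2$ consists of the finite disjoint unions of maps $s_1\times s_2$. It is expansive if both factors are, and purely infinite minimal if both factors are. Corollary~\ref{cor:intro}(i) is therefore a case of the following complete answer.

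\begin{theorem}\label{thm:product}
Let $\Psi_1,\Psi_2$ be expansive. Then $\Psi_1\times\Psi_2$ satisfies~(c) if and only if, for $i=1,2$, either $\Psi_i$ satisfies~(c) or the other factor has no invariant probability measure.
\end{theorem}
\begin{proof}
For expansive pseudogroups, (c) is equivalent to the extension property. The algebras $R_1,R_2$ of the factors are commuting subalgebras of $R$, and their left ideals $J_1,J_2$ lie in $J$. By \eqref{eq:join} and Lemma~\ref{lem:vanish}, a module map $\varphi$ that vanishes on $J_1\cup J_2$ is zero. For sufficiency, we achieve this by subtracting inner maps. Up to symmetry there are three cases.

If neither factor has an invariant probability measure, choose regular elements $\Delta_i\in J_i$ and arrange that $\varphi(\Delta_1)=0$. Then $\varphi(J_2)=0$. In particular $\varphi(\Delta_2)=0$, and so $\varphi(J_1)=0$.

If $\Psi_1$ satisfies~(c) and has no invariant probability measure, arrange that $\varphi(J_1)=0$. As $J_1$ contains a regular element, $\varphi(J_2)=0$.

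If both factors satisfy~(c), again arrange that $\varphi(J_1)=0$. By \eqref{eq:commute}, $\varphi(J_2)$ lies in the closed $R_2$-invariant subspace $\{v:\pi(J_1)v=0\}$. So $\varphi|_{J_2}$ is the inner map of a vector in this subspace, and subtracting that map preserves $\varphi(J_1)=0$.

Conversely, suppose that the product satisfies~(c) and that $\Psi_2$ has an invariant probability measure $\mu$. Let $\kappa$ be the tight representation of $\Psi_2$ on $L^2(\mu)$ by translations. Given a tight representation $\pi_1$ of $\Psi_1$ with a cocycle $c_1$, put
\[
\pi(s_1\times s_2)=\pi_1(s_1)\otimes\kappa(s_2),\qquad c(s_1\times s_2)=c_1(s_1)\otimes\kappa(s_2)\mathbf 1.
\]
Both are additive on disjoint unions in each variable, so they extend to a tight representation and a cocycle of the product. This cocycle is a coboundary. Projecting $L^2(\mu)$ to the constants shows that $c_1$ is one as well. If $m$ is a quasi-current of $\Psi_1$, then the image of $m\otimes\mu$ under the proper map $(K,y)\mapsto K\times\{y\}$ is a quasi-current of the product. Indeed, the condition is immediate for maps $s_1\times s_2$, and it passes to disjoint unions because $\cK(U\sqcup V)\setminus(\cK(U)\cup\cK(V))$ is compact. Hence $m$ is finite, and $\Psi_1$ satisfies~(c).
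\end{proof}

\subsection{Twisted Brin--Thompson groups}
Let $\Psi_V$ be the pseudogroup on $\mathfrak C=\{0,1\}^\N$ generated by the maps $\omega\mapsto0\omega$ and $\omega\mapsto1\omega$. Let a countable group $G$ act faithfully on a non-empty countable set $S$. Let $\Psi$ be the pseudogroup on $\mathfrak C^S$ generated by a copy of $\Psi_V$ in each coordinate and by $G$, which permutes the coordinates. It is purely infinite minimal. The twisted Brin--Thompson group $SV_G$ consists of the homeomorphisms of $\mathfrak C^S$ that belong to $\Psi$. Belk and Zaremsky \cite{BZ} proved that $SV_G$ is simple, so it equals its normal subgroup $A(\Psi)$. They also proved that it is finitely generated if and only if $G$ is finitely generated and has finitely many orbits on $S$.

\begin{theorem}
The group $SV_G$ has property~$(T)$ if and only if it is finitely generated and $|S|\ge2$.
\end{theorem}
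\begin{proof}
Kazhdan groups are finitely generated. If $|S|=1$, then the counting measure on the set of cylinders $w\mathfrak C$ is an infinite quasi-current, because each element of $\Psi_V$ maps all but finitely many of the cylinders in its domain to cylinders.

Now let $SV_G$ be finitely generated and $|S|\ge2$. Expansivity is witnessed by generators of $G$, the two generators of $\Psi_V$ in one coordinate from each orbit, and the inverses of all these. Fix a regular element for $\Psi_V$. For $x\in S$, let $\Delta_x\in J_x\subseteq J$ be the copies, in coordinate $x$, of this element and of the left ideal of $\Psi_V$.

Let $\varphi$ be a module map. Fix $x\in S$ and arrange that $\varphi(\Delta_x)=0$. Then $\varphi(J_y)=0$ for all $y\ne x$. Since such a $y$ exists and $\Delta_y$ commutes with $J_x$, also $\varphi(J_x)=0$. For $g\in G$ we have
\[
\Delta_{gx}(g-1)=g\Delta_x-\Delta_{gx},
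\]
and hence $\varphi(g-1)=0$. By \eqref{eq:join} and Lemma~\ref{lem:vanish}, $\varphi=0$. So $\Psi$ has the extension property, and Theorems~\ref{thm:criterion} and~\ref{thm:intro} apply.
\end{proof}

\subsection{Lattices in products of trees}
Let $\Lambda$ and $Y_1,Y_2$ be as in Corollary~\ref{cor:intro}(iii), with degrees $d_1,d_2\ge4$ and base vertices $o_1,o_2$. Let $\Psi$ be the pseudogroup generated by $\Lambda$ on $X=\partial Y_1\times\partial Y_2$. Let $B_1\subseteq\Lambda$ consist of the elements that move $o_1$ to a neighbour and fix $o_2$, and define $B_2$ symmetrically. These sets are symmetric, and together they generate $\Lambda$. Let $\cP_i$ be the partition of $X$ according to the first edge of the ray from $o_i$. The translates of $\cP_1$ and $\cP_2$ separate points, so $\Psi$ is expansive.

\begin{lemma}\label{lem:trees}
The pseudogroup $\Psi$ is purely infinite minimal.
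\end{lemma}
\begin{proof}
Let $Z$ be the cell of $\cP_1\vee\cP_2$ given by the neighbours $ao_1$ and $bo_2$, where $a\in B_1$ and $b\in B_2$. Since a non-empty clopen set contains arbitrarily many disjoint ones, it suffices to move $Z$ by an element of $\Lambda$ into any given non-empty clopen set $U$. The set $U$ contains the product of the shadows of two vertices $x_1\ne o_1$ and $x_2\ne o_2$. There are $(d_1-1)(d_2-1)$ elements $g\in\Lambda$ such that $go_i$ is a child of $x_i$ for $i=1,2$. For these, $gZ\subseteq U$ unless $gao_1=x_1$ or $gbo_2=x_2$. In the first case $ga(o_1,o_2)=(x_1,go_2)$, so $g$ is determined by $go_2$, which leaves at most $d_2-1$ possibilities. The second case leaves at most $d_1-1$. Finally, $(d_1-1)(d_2-1)>d_1+d_2-2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}(iii)]
By Lemma~\ref{lem:trees}, it remains to verify the extension property. Put
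\[
Q_i=Q_{\cP_i},\qquad\Delta_i=Q_i+\sum_{b\in B_i}(1-b).
\]
The elements of $B_1$ commute with $Q_2$, and those of $B_2$ commute with $Q_1$.

Let $\pi$ be a representation on $H$. The group $M=\langle B_2\rangle$ permutes the set $N$ of neighbours of $o_1$, so it acts on $H^N$ by $(\tilde\pi(g)v)_y=\pi(g)v_{g^{-1}y}$. We let the operators $\pi(e_U)$ act diagonally. We claim that the positive operator
\[
\tilde\Delta=\pi(Q_2)+\sum_{b\in B_2}(1-\tilde\pi(b))
\]
is invertible. Otherwise there are unit vectors $v_k$ that are asymptotically $M$-invariant and asymptotically killed by $Q_2$. They are then asymptotically killed by the $M$-conjugates of $Q_2$, and by \eqref{eq:join} also by $Q_\cP$ for every partition $\cP$ pulled back from $\partial Y_2$. A limit of $U\mapsto\|\pi(e_{\partial Y_1\times U})v_k\|^2$ is thus an $M$-invariant probability measure on $\partial Y_2$. This is impossible, because $M$ acts simply transitively on the vertices of $Y_2$ and hence non-elementarily. The claim follows. Restricting to constant vectors shows that $\Delta_2$ is regular.

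Let $\varphi$ be a module map, and arrange that $\varphi(\Delta_2)=0$. Then $\varphi(Q_1)=0$. For $a\in B_1$ and $b\in B_2$ there are unique $b'\in B_2$ and $a'\in B_1$ with $ab=b'a'$. For fixed $a$, the map $b\mapsto b'$ is a bijection of $B_2$, and $a'o_1=b'^{-1}ao_1$. Therefore
\[
(a-1)\Delta_2=Q_2(a-1)+\sum_{b'\in B_2}\bigl((a-1)-b'(a'-1)\bigr).
\]
Applying $\varphi$, we find that the vector $v\in H^N$ with $v_{ao_1}=\varphi(a-1)$ satisfies $\tilde\Delta v=0$. So $\varphi(a-1)=0$ for all $a\in B_1$, and hence $\varphi(\Delta_1)=0$. By symmetry, $\varphi$ also vanishes on $Q_2$ and on $b-1$ for $b\in B_2$. It then vanishes on $g-1$ and on $gQ_ig^{-1}=gQ_i(g^{-1}-1)+gQ_i$ for all $g\in\Lambda$. Now \eqref{eq:join} and Lemma~\ref{lem:vanish} give $\varphi=0$.
\end{proof}

\subsection{Actions of Kazhdan groups}
An action on $X$ is \emph{expansive} if the translates of some partition separate points. If the acting group is Kazhdan, the criterion reduces to a statement about invariant measures.

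\begin{proposition}\label{prop:kazhdan}
Let $\Psi$ be generated by an expansive action of a countable Kazhdan group $\Lambda$ on $X$. Then $A_n$ has property~$(T)$ for large $n$ if and only if every $\Lambda$-invariant Radon measure on $\cK$ is finite.
\end{proposition}
\begin{proof}
Since $\Lambda$ is finitely generated, $\Psi$ is expansive. A cocycle of $\Psi$ in a tight representation is determined by its restriction to $\Lambda$, and this restriction is a coboundary. Every $\Lambda$-invariant Radon measure on $\cK$ is a quasi-current. By Lemma~\ref{lem:hellinger}, every quasi-current is at finite Hellinger distance from such a measure. Now apply Theorem~\ref{thm:intro}.
\end{proof}

For the full shift $\{0,1\}^\Lambda$ of an infinite Kazhdan group, the counting measure on the pairs $\{0,\delta_g\}$ is an infinite invariant Radon measure. So the condition on quasi-currents does not follow from the other two conditions in~(c). Our last example shows that stabilization cannot be omitted from Theorem~\ref{thm:intro} in general.

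\begin{example}\label{ex:linear}
Let $k=\F_3((t^{-1}))$, with $|t|=3$. The group $\Lambda=\SL_3(\F_3[t])$ is a lattice in $\SL_3(k)$ and hence Kazhdan \cite{BHV}. It acts on $X=(k/\F_3[t])^3$, which we equip with the metric induced by the maximum norm. Every $3$-cycle in $X$ is trivial near the fixed point $0$, whereas every other point is moved by some $3$-cycle. So $A(\Psi)$ is not finitely generated. We claim that $A_n$ is nevertheless Kazhdan for large $n$.

Let $\Sigma$ consist of the twelve elementary matrices $E_{ij}(\pm t)$. Each of them changes $\ell(K)=-\log_3\diam K\ge1$ by at most one. Suppose that $\ell(K)\ge2$. Let $v\in k^3$ be the shortest representative of the difference of two points of $K$ at maximal distance, and choose $j$ with $|v_j|=\|v\|$. The four matrices $E_{ij}(\pm t)$, $i\ne j$, triple the norm of $v$. Only the matrices $E_{jl}(\pm t)$ can decrease it, and for each $l$ at most one sign does, because $|(v_j+tv_l)+(v_j-tv_l)|=\|v\|$. Hence
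\[
\sum_{g\in\Sigma}\bigl(\ell(gK)-\ell(K)\bigr)\le-2\qquad\text{if }\ell(K)\ge2.
\]
In particular, the action is expansive. Let $m$ be an invariant Radon measure on $\cK$. For $L\in\N$, the function $f=\min(\ell-L,0)$ has compact support, so
\[
0=\int\sum_{g\in\Sigma}\bigl(f(gK)-f(K)\bigr)\,dm(K)\le12\,m(\ell=1)-2\,m(2\le\ell\le L).
\]
Letting $L\to\infty$ shows that $m$ is finite, and Proposition~\ref{prop:kazhdan} proves the claim.
\end{example}

\begin{thebibliography}{MBNZ26}

\bibitem[BHV08]{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property $(T)$}, Cambridge University Press, 2008.

\bibitem[BZ22]{BZ} J.~Belk and M.~C.~B.~Zaremsky, \emph{Twisted Brin--Thompson groups}, Geom. Topol. \textbf{26} (2022).

\bibitem[Bri04]{Brin} M.~G.~Brin, \emph{Higher dimensional Thompson groups}, Geom. Dedicata \textbf{108} (2004).

\bibitem[BM00]{BM} M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES \textbf{92} (2000).

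\bibitem[EJ10]{EJ} M.~Ershov and A.~Jaikin-Zapirain, \emph{Property $(T)$ for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010).

\bibitem[Exe08]{Exel} R.~Exel, \emph{Inverse semigroups and combinatorial $C^*$-algebras}, Bull. Braz. Math. Soc. \textbf{39} (2008).

\bibitem[Far03]{Farley} D.~S.~Farley, \emph{Proper isometric actions of Thompson's groups on Hilbert space}, Int. Math. Res. Not. (2003).

\bibitem[FWZ26]{FWZ} F.~Fournier-Facio, X.~Wu and M.~C.~B.~Zaremsky, \emph{Abstract twisted Brin--Thompson groups}, arXiv:2603.24687.

\bibitem[JM13]{JM} K.~Juschenko and N.~Monod, \emph{Cantor systems, piecewise translations and simple amenable groups}, Ann. of Math. \textbf{178} (2013).

\bibitem[KKN21]{KKN} M.~Kaluba, D.~Kielak and P.~W.~Nowak, \emph{On property $(T)$ for $\Aut(F_n)$ and $\SL_n(\mathbb Z)$}, Ann. of Math. \textbf{193} (2021).

\bibitem[KN13]{KN} I.~Kapovich and T.~Nagnibeda, \emph{Subset currents on free groups}, Geom. Dedicata \textbf{166} (2013).

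\bibitem[Kaz67]{Kazhdan} D.~Kazhdan, \emph{Connection of the dual space of a group with the structure of its closed subgroups}, Funct. Anal. Appl. \textbf{1} (1967).

\bibitem[KS97]{KS} N.~Korevaar and R.~Schoen, \emph{Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. \textbf{5} (1997).

\bibitem[MBNZ26]{MBNZ} N.~Matte Bon, V.~Nekrashevych and T.~Zheng, \emph{Commensurating actions and self-similar groups}, arXiv:2607.13776.

\bibitem[Mat15]{Matui15} H.~Matui, \emph{Topological full groups of one-sided shifts of finite type}, J. Reine Angew. Math. \textbf{705} (2015).

\bibitem[Mat16]{Matui16} H.~Matui, \emph{\'Etale groupoids arising from products of shifts of finite type}, Adv. Math. \textbf{303} (2016).

\bibitem[Mok95]{Mok} N.~Mok, \emph{Harmonic forms with values in locally constant Hilbert bundles}, J. Fourier Anal. Appl., special issue (1995).

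\bibitem[Nek19]{Nek} V.~Nekrashevych, \emph{Simple groups of dynamical origin}, Ergodic Theory Dynam. Systems \textbf{39} (2019).

\bibitem[Nit26]{Nitsche} M.~Nitsche, computer-free proof of property $(T)$ for $\Aut(F_n)$ in large rank (2026), as cited and described in \cite{SS}.

\bibitem[Ols85]{Olshanski} G.~I.~Olshanski, \emph{Unitary representations of the infinite symmetric group: a semigroup approach}, in: Representations of Lie groups and Lie algebras, Akad\'emiai Kiad\'o, 1985.

\bibitem[SS26]{SS} R.~Sauer and E.~Schesler, \emph{Higher Brin--Thompson groups are Kazhdan}, with an appendix by F.~Fournier-Facio, arXiv:2610.09524.

\bibitem[Sha00]{Shalom} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000).

\end{thebibliography}
\end{document}
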